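# Independence of iterated Whitehead doubles and the rank of satellite operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a knot whose instanton invariant $\tau^\sharp(K)$ is positive, such as the right-handed trefoil. We prove that its iterated positive Whitehead doubles $Wh(K), Wh^2(K),\dots$ are linearly independent in the smooth concordance group. We show that the $n$-fold Whitehead doubles have infinite rank modulo the $(n+1)$-fold doubles. We also prove the Hedden–Pinzón-Caicedo infinite rank conjecture for every satellite operator on which $\tau^\sharp$ is non-constant. Finally, the iterated positive Whitehead doubles of the Borromean rings are pairwise non-concordant.

## 1. Introduction

Everything is smooth and oriented, and homology spheres are integral. We write $\mathcal C$ for the knot concordance group, $U$ for the unknot, $T$ for the right-handed trefoil, and $Wh$ for the positive untwisted Whitehead double.

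A *pattern* is a knot $P$ in the exterior of an unknot $\eta$, called its *axis*. Its *rank* is the rank of the subgroup $\langle P(\mathcal C)\rangle$ generated by the satellites $P(K)$. We call $P$ *Whitehead-like* if it has winding number zero and $P(U)=U$. Satellites with such a pattern have Alexander polynomial one, so they are topologically slice by Freedman's theorem.

### Previous results

Rudolph [R] and Hedden [H] showed that no $Wh^n(K)$ is slice if $K$ is nontrivial and strongly quasipositive, or more generally if $\tau(K)>0$. Levine [L] proved non-sliceness for the positive Whitehead doubles of iterated Bing doubles of such knots, and of the generalized Borromean links. It is much harder to distinguish these objects from one another. Three problems have guided the subject.

1. *Are the iterated doubles of a fixed knot independent?* The best result I know is Park's [P]: the two knots $Wh(T_{2,2m+1})$ and $Wh^2(T_{2,2m+1})$ are independent for $m\ge2$. The problem is recorded as open in [Ch]. The infinite independent families of doubles in [HK, PC, NST, DHMS] vary the companion.

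2. *For a non-constant $P$ of winding number zero, does $\langle P^n(\mathcal C)\rangle/\langle P^{n+1}(\mathcal C)\rangle$ have infinite rank?* This was asked by Hedden and Pinzón-Caicedo [HPC]. Cha and Kim [CK] proved it when the axis has nonzero Blanchfield self-pairing. That hypothesis excludes every Whitehead-like pattern.

3. *Does every non-constant satellite operator have infinite rank?* This is [HPC, Conjecture 2]. It is known for nonzero winding number and under a linking number condition in the branched double cover [HPC]. It is also known under the Blanchfield condition [CK], and for patterns satisfying a rational tangle unknotting condition [DHMS].

### New results

Let $\tau^\sharp$ be the instanton concordance homomorphism of Baldwin and Sivek [BS1]. It is positive on non-slice quasipositive knots and on alternating knots of negative signature.

**Theorem A.** *If $\tau^\sharp(K)>0$, then the knots $Wh^n(K)$, $n\ge1$, are linearly independent in $\mathcal C$.*

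*More generally, suppose $K_0$ can be unknotted by changing positive crossings, and $K_n=P_n(K_{n-1})$ for arbitrary Whitehead-like patterns $P_n$. Then those $K_n$, $n\geq 0$, with $\tau^\sharp(K_n)\neq0$ are linearly independent.*

**Theorem B.** *Let $P$ be Whitehead-like and $n\ge2$. If $\tau^\sharp(P^n(K))\ne0$ for some $K$, then $\langle P^n(\mathcal C)\rangle/\langle P^{n+1}(\mathcal C)\rangle$ has infinite rank. In particular this holds for $P=Wh$ and all $n\ge2$.*

For $Wh$, the levels $n=0,1$ follow from earlier work (Remark 5.3). So Problem 2 has a positive answer for Whitehead doubling.

**Theorem C.** *Let $P$ be any pattern. Suppose that $K\mapsto\tau^\sharp(P(K))$ is non-constant, or more generally that $K\mapsto\tau^\sharp(R(P(K)))$ is non-constant for some pattern $R$. Then $P$ has infinite rank, even when restricted to knots of Alexander polynomial one.*

**Theorem D.** *Let $L$ be a generalized Borromean link with at least three components, or an iterated Bing double of a nontrivial strongly quasipositive knot. Then $L, Wh(L), Wh^2(L),\dots$ are pairwise non-concordant, and none is slice.*

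The proofs use the invariant $r_0$ of Nozaki, Sato and Taniguchi [NST], through
$$\rho(K)=\inf_{m\ge1} r_0\big(S^3_{1/m}(K)\big).$$
There are two main new points. First, a single surgery on $J$ is related by definite cobordisms to *all* the surgeries $S^3_{1/m}(P(J))$. This forces Whitehead-like patterns to increase $\rho$ strictly. Second, a local energy estimate shows that, after two iterations, the increase is bounded below independently of the companion.

We do not settle Problem 3 in full. We also prove nothing about doubles with mixed clasp signs, or about topological sliceness of the links in Theorem D.

## 2. Results quoted from gauge theory

A cobordism $W$ *from $Y$ to $Y'$* has $\partial W=-Y\sqcup Y'$. "Negative definite" allows $b_2=0$.

Each homology sphere $Y$ has a homology cobordism invariant $r_0(Y)\in(0,\infty]$, with $r_0(S^3)=\infty$ and the following properties.

* **(R1)** If $W$ is a negative definite cobordism from $Y$ to $Y'$ with $H_1(W)=0$, then $r_0(Y)\le r_0(Y')$. The inequality is strict if $\pi_1(W)=1$ and $r_0(Y')<\infty$ [NST, Theorem 1.1].
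* **(R2)** $r_0(Y\#Y')\ge\min\{r_0(Y),r_0(Y')\}$ [NST, Theorem 1.1].
* **(R3)** If $\tau^\sharp(K)>0$, then $r_0(S^3_1(K))<\infty$. Indeed, the Frøyshov invariant of $S^3_1(K)$ is then negative [BS2, Theorem 1.4 and its proof], and [NST, Corollary 1.3] applies.

The homomorphism $\tau^\sharp$ is defined as $\lim_{N}\nu^\sharp(\#^NK)/2N$, where $\nu^\sharp$ is an integer invariant of unoriented knots.

* **(T1)** $|\nu^\sharp-2\tau^\sharp|\le1$ and $|\tau^\sharp|\le g_4$. The closure of a $b$-strand braid of writhe $e$ satisfies $e-b\le2\tau^\sharp-1$. In particular, $\tau^\sharp$ equals the genus for strongly quasipositive knots [BS1].
* **(T2)** If $\tau^\sharp(K)>0$, then $\tau^\sharp(Wh(K))=1$. This is [LY, Theorem 1.7], together with the equality $\tau^\sharp=\tau_I$ of [GLW].

Sections 5 and 6 also use parts of the constructions of $r_0$ and $\nu^\sharp$, which we recall there.

## 3. Definite cobordisms

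For homology spheres, write $Y\succeq Y'$ if there is a negative definite cobordism $W$ from $Y$ to $Y'$ with $H_1(W)=0$. Write $(Y,K)\succeq(Y',K')$ if some such $W$ contains an annulus $A$ from $K$ to $K'$ with $[A]=0\in H_2(W,\partial W)$. For knots in $S^3$ we write simply $K\succeq K'$. Orders of this kind go back to [CG, CHH].

The relation is transitive, holds between concordant knots, and is compatible with connected sum. In particular, $K\succeq U$ implies $U\succeq -K$.

**Lemma 3.1.** *If $(Y,K)\succeq(Y',K')$, then $(Y,P(K))\succeq(Y',P(K'))$ for every pattern $P$, and $Y_{1/m}(K)\succeq Y'_{1/m}(K')$ for every $m$.*

*Proof.* Since $[A]=0$, a normal framing of $A$ restricts to the Seifert framing at both ends. Inserting $P\times I$ in a neighborhood of $A$ proves the first claim.

The exterior $E$ of $A$ has $H_1(E)=\mathbb Z$, generated by the meridian. Perform $1/m$ surgery on each level of $A$ to obtain $W_m$, so that $W_0=W$. Mayer–Vietoris gives $H_1(W_m)=0$ and identifies $H_2(W_m)$ with the quotient of $H_2(E)$ by the class of the peripheral torus. Hence the intersection form is independent of $m$. ∎

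A *right-handed twist* along an unknot $c\subset S^3$ means $-1$ surgery on $c$. It raises the framing of a framed knot $\eta$ by $\operatorname{lk}(c,\eta)^2$. Every crossing change is a right-handed twist along a small circle around two strands. The strands are antiparallel for a change from positive to negative, and parallel for a change from negative to positive.

Let $\eta=\bigcup\eta_i\subset S^3$ be a framed link, and let $J_i\subset Z_i$ be knots in homology spheres. Form $Y(\eta)$ by replacing a neighborhood of each $\eta_i$ with the exterior $E_{J_i}$. The longitude of $J_i$ is glued to the meridian of $\eta_i$, and the meridian of $J_i$ to the framing curve of $\eta_i$. The result is a homology sphere.

If $\eta$ is an unknot with framing $-k$, its Seifert longitude is identified with $\mu_J+k\lambda_J$. Hence
$$Y(\eta)=Z_{1/k}(J).\tag{1}$$
If $\eta$ is the $0$-framed axis of $P$, then $(Y(\eta),P(U))=(Z,P(J))$.

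**Lemma 3.2.** *Let $Q$ be a knot disjoint from $\eta$. Suppose a right-handed twist along $c$, with $\operatorname{lk}(c,Q)=0$, carries $(\eta,Q)$ to $(\eta',Q')$. Then $(Y(\eta),Q)\succeq(Y(\eta'),Q')$.*

*Proof.* A spanning disk for $c$ meets the neighborhood of $\eta_i$ in meridian disks. Replace these by Seifert surfaces for $J_i$. This shows that the Seifert framing of $c$, and its linking number with $Q$, are the same in $Y(\eta)$ as in $S^3$. Attach a $-1$-framed handle to $Y(\eta)\times I$ along $c$, and take the annulus $Q\times I$. ∎

Taking $\eta$ empty shows that $K\succeq K'$ whenever $K'$ is obtained from $K$ by changing positive crossings.

The next proposition is the main geometric step. Unknotting an axis by blow-ups is a device used in branched covers in [HK, HPC]. We apply it in the complement of the pattern, so that the result does not depend on any later surgery.

**Proposition 3.3.** *For each Whitehead-like $P$ there is an integer $k=k(P)\ge1$ such that, for every knot $J$ in a homology sphere $Z$,*
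$$(Z_{1/k}(J),U)\succeq(Z,P(J)).$$
*Consequently $Z_{1/k}(J)\succeq Z_{1/m}(P(J))$ for all $m$.*

*Proof.* The axis $\eta$ is null-homotopic in the solid torus $S^3\setminus P(U)$. So it is obtained from a small unknot $\eta_0$, split from $P(U)$, by isotopies and self-crossing changes in the complement of $P(U)$.

Realize these changes by right-handed twists along small circles, each having linking number zero with $P(U)$. Each twist raises the framing by $0$ or $4$. Add one twist along a meridian of $\eta$, so that the total increase $k$ is positive.

Give $\eta_0$ the framing $-k$, so that $\eta$ receives the framing $0$. Lemma 3.2 and (1) give the first claim. Lemma 3.1 gives the second. ∎

**Lemma 3.4.** *For $m\ge1$, $\;S^3_{1/(2m)}(K_1)\#S^3_{1/(2m)}(K_2)\succeq S^3_{1/m}(K_1\#K_2)$.*

*Proof.* The knot $K_1\#K_2$ is obtained from an unknot by inserting $E_{K_1}$ and $E_{K_2}$ along two $0$-framed meridians. After $1/m$ surgery on that unknot, the meridians form the torus link $\eta=T_{2,-2m}$, with both framings $-m$. Thus $Y(\eta)=S^3_{1/m}(K_1\#K_2)$.

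This link is obtained from the unlink by $m$ crossing changes between its two components. Each is a right-handed twist that raises both framings by one. Start from the unlink with framings $-2m$, and apply Lemma 3.2 and (1). ∎

For a link $L\subset S^3$ with vanishing linking numbers, let $S^3_{1/m}(L)$ denote $1/m$ surgery on every component. Put
$$f_m(L)=r_0(S^3_{1/m}(L)).$$
This is a concordance invariant of $L$. For knots, the next lemma is the argument of [NST].

**Lemma 3.5.** *$f_{m+1}(L)\le f_m(L)$, strictly if $f_m(L)<\infty$.*

*Proof.* The manifold $S^3_{1/(m+1)}(L)$ is $+1$ surgery on the longitudes of $L$ in $S^3_{1/m}(L)$. The trace of this surgery is positive definite. It is simply connected, because killing the longitudes also kills the meridians $\mu_i=\lambda_i^{-m}$. Reverse its orientation and apply (R1). ∎

## 4. Proofs of Theorems A and D

Define $\rho:\mathcal C\to[0,\infty]$ by $\rho(K)=\inf_{m\ge1}f_m(K)$.

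**Proposition 4.1.**

1. *$\rho(U)=\infty$ and $\rho(K\#K')\ge\min\{\rho(K),\rho(K')\}$.*
2. *If $K\succeq K'$, then $\rho(K)\le\rho(K')$. If $K\succeq U$, then $\rho(-K)=\infty$.*
3. *If $\tau^\sharp(K)>0$, then $\rho(K)<\infty$.*
4. *If $P$ is Whitehead-like, then $\rho(P(J))\ge\rho(J)$, strictly if $\rho(P(J))<\infty$.*

*Proof.* Part 1 follows from Lemma 3.4, (R1) and (R2). Part 2 follows from Lemma 3.1 and (R1). Part 3 follows from (R3).

For part 4, let $k=k(P)$. Proposition 3.3 and Lemma 3.5 give
$$\rho(P(J))\ \ge\ f_k(J)\ \ge\ f_{k+1}(J)\ \ge\ \rho(J).\tag{2}$$
If the left side is finite, then $f_k(J)$ is finite, and the middle inequality is strict. ∎

We use the following form of the independence argument in [NST].

**Lemma 4.2.** *Let $v:\mathcal C\to[0,\infty]$ satisfy $v(x+y)\ge\min\{v(x),v(y)\}$. Let $H$ be a subgroup on which $v\ge b$, where $b\le\infty$. Suppose that $v(-x_i)=\infty$ for all $i$, and that the values $v(x_i)$ are distinct and less than $b$. Then the $x_i$ are linearly independent in $\mathcal C/H$.*

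*Proof.* Suppose $\sum a_ix_i=h\in H$ is a nontrivial relation. Among the indices with $a_i\neq0$, let $j$ minimize $v(x_j)$. After changing signs, $a_j>0$. Then
$$x_j=h+(a_j-1)(-x_j)-\sum_{i\ne j}a_ix_i$$
writes $x_j$ as a finite sum of elements on which $v>v(x_j)$. This is a contradiction. ∎

**Proof of Theorem A.** We prove the general statement first. Since $K_0\succeq U$, Lemma 3.1 gives $K_n\succeq U$ for all $n$. Hence $\rho(-K_n)=\infty$.

By Proposition 4.1(3), this forces $\tau^\sharp(K_n)\ge0$, and $\rho(K_n)$ is finite whenever $\tau^\sharp(K_n)\ne0$. By Proposition 4.1(4), the finite values in the sequence $\rho(K_n)$ are distinct. Apply Lemma 4.2 with $H=0$ and $b=\infty$.

For the first statement, take $K_0=Wh(K)$, which is unknotted by changing a positive crossing in its clasp. Take every $P_n=Wh$. By (T2), all the $K_n$ have $\tau^\sharp=1$. ∎

From now on, write $D_n=Wh^n(T)$. These knots are strongly quasipositive of genus one [R].

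**Proof of Theorem D.** We first show that $f_1(Wh^nL)<\infty$ for $n\ge1$.

The components of the Whitehead link can be exchanged by an isotopy. It follows that $+1$ surgery on the pattern $Wh^n$ turns its solid torus into the exterior of $D_{n-1}$, with meridian and longitude exchanged. Fix a component $L_1$ of $L$, and perform this surgery at all the other components.

The exterior of $L$ is a tree of copies of the exterior of the Borromean rings, glued by exchanging meridians and longitudes. For a Bing double, the exterior of the companion is glued in the same way at the root.

Gluing $E_J$ and $E_{J'}$ in this way to two boundary tori of the Borromean exterior gives the exterior of Levine's knot $D_{J,0}(J',0)$. This knot bounds the plumbing of the $0$-framed annuli on $J$ and $J'$. By results of Rudolph, it is nontrivial and strongly quasipositive whenever $J$ and $J'$ are (see [L, §4]).

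Working along the tree towards $L_1$, we find that the surgeries turn $L_1$ into a nontrivial strongly quasipositive knot $K'\subset S^3$. Hence $S^3_1(Wh^nL)=S^3_1(Wh^nK')$. Its $r_0$ is finite by (T1), (T2) and (R3). By Lemma 3.5, $f_m(Wh^nL)$ is finite for all $m,n\ge1$.

Now let $k=k(Wh)$. Apply Proposition 3.3 to one component at a time, taking $Z$ to be the result of surgery on the others. Seifert framings are unaffected, since all linking numbers vanish. Together with Lemma 3.5, this gives
$$f_{k+1}(Wh^nL)<f_k(Wh^nL)\le f_{k+1}(Wh^{n+1}L)<\infty\qquad(n\ge0).$$
So $f_{k+1}$ distinguishes the links from each other. It equals $\infty$ on slice links. ∎

## 5. A uniform energy gap

We now make the strict inequality in (R1) uniform over infinite families of manifolds.

**Theorem 5.1.** *Let $B$ be a compact connected 3-manifold. Let $c\subset\operatorname{int}B$ be a link whose components normally generate a perfect subgroup of $\pi_1(B)$. Then there is $\varepsilon=\varepsilon(B,c)>0$ with the following property.*

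*Suppose $B$ is embedded in a homology sphere $Y$ so that $c$ has vanishing linking numbers and normally generates $\pi_1(Y)$. Let $Y'$ be $+1$ surgery on all components of $c$. Then*
$$r_0(Y')+\varepsilon\le r_0(Y).$$

*Proof.* The components $c_i$ are null-homologous in $B$, so their $+1$ framings do not depend on $Y$. Fix a metric on $B$ and disjoint $+1$-framed neighborhoods $S^1\times D^2$ of the $c_i$. The constants $\sigma,\delta,C_0,C_1,C_2$ below are independent of $Y$.

For $g\in SU(2)$, let $|g|$ be the operator norm of $g-1$. For an $SU(2)$ connection $a$ on $B$, put
$$u(a)=\sum_i\int_{D^2}\big|\operatorname{hol}_a(c_{i,z})\big|\,dz.$$
Here $c_{i,z}$ is the parallel copy $S^1\times\{z\}$ of $c_i$, and $dz$ is the area measure normalized to have mass one.

The function $u$ is gauge invariant. The holonomies of two connections around a loop differ by at most the integral of the norm of their difference along the loop. Hence
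$$|u(a)-u(a')|\le C_1\|a-a'\|_{L^2(B)}.\tag{3}$$

**Step 1: there is $\sigma>0$ such that every flat $a$ has $u(a)=0$ or $u(a)\ge3\sigma$.**

The function $|\cdot|$ is invariant under conjugation and inversion. It satisfies $|gh|\le|g|+|h|$ and the classical commutator estimate $|[g,h]|\le2|g||h|$.

Let $x_i\in\pi_1(B)$ represent $c_i$. By perfectness, each $x_i$ is a product of commutators of products of conjugates of the $x_j^{\pm1}$. Fix such expressions. If $a$ is flat with holonomy $h$, then $u(a)=\sum|h(x_i)|$. The fixed expressions give $u(a)\le C\,u(a)^2$ for a constant $C$, which proves the claim.

**Step 2: there is $\delta>0$ such that $u(a)\in[\sigma,2\sigma]$ implies $\|F_a\|_{L^2(B)}\ge\delta$.**

Otherwise, take a sequence with $u\in[\sigma,2\sigma]$ and curvature tending to zero in $L^2$. Since $2>\frac12\dim B$, Uhlenbeck's weak compactness theorem applies [W, Theorem A]. After gauge transformations, a subsequence converges weakly in $L^2_1$, hence strongly in $L^2$, to a flat connection. By (3), the limit contradicts Step 1.

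**Step 3: an instanton with controlled energy.**

We may assume $r_0(Y)<\infty$. Let $W$ be the trace of the surgery with its orientation reversed. It is a simply connected negative definite cobordism from $Y'$ to $Y$, so $r_0(Y')\le r_0(Y)$. Attach cylindrical ends to $W$, writing the end at $Y$ as $Y\times(-\infty,0]$.

The 2-handles give disjoint copies $H_i$ of $D^2\times D^2$ in $W$, in which the disk $D^2\times\{z\}$ has boundary $c_{i,z}\subset Y\times\{0\}$. Choose a metric on $Y$ extending the one on $B$. Then choose a metric on the 4-manifold that is a product on the ends and agrees on each $H_i$ with a metric fixed independently of $Y$.

We recall the construction in [NST, §§2–3], with rational coefficients.

* For a regular value $r>0$ of the Chern–Simons functional there is a complex $CI^{[0,r]}(Y)$. It is generated by the irreducible critical points of the perturbed functional whose values lie between a level just below $0$ and $r$. Any metric and any sufficiently small regular perturbation may be used.
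* Counting flow lines to the trivial connection defines a cocycle $\theta_Y$. The invariant $r_0(Y)$ is the supremum of the $r$ for which $[\theta_Y]=0$.
* Counting perturbed instantons on $W$ gives a chain map $CI^{[0,r]}(Y)\to CI^{[0,r]}(Y')$. It pulls $[\theta_{Y'}]$ back to a nonzero multiple of $[\theta_Y]$.

Choose regular values $r>r_0(Y)$ and $0<r'<r_0(Y')$. There is a cycle in $CI^{[0,r]}(Y)$ on which $\theta_Y$ is nonzero. Its image is a cycle on which $\theta_{Y'}$ is nonzero, so the image does not lie in the subcomplex $CI^{[0,r']}(Y')$. Hence there is a perturbed instanton $A$, with irreducible limits, along which the perturbed functional drops by at most $r-r'$.

On each end, $A$ is a gradient flow line, and the drop is a fixed positive multiple of the integral of the squared speed. Across $W$, the drop in the unperturbed functional is a fixed positive multiple of $\int_W(|F_A|^2-2|F_A^+|^2)$. The term $F_A^+$ is bounded by the perturbation.

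Write $A$ on $Y\times(-\infty,0]$ as a path $a_t$ in temporal gauge. We obtain
$$\mathcal E:=\int_{-\infty}^0\|\dot a_t\|_{L^2(Y)}^2\,dt+\int_W|F_A|^2\ \le\ C_0(r-r')+o(1).\tag{4}$$
Here $C_0$ is universal, and $o(1)$ tends to zero with the perturbations, for fixed $Y$.

**Step 4: a lower bound for $\mathcal E$.**

The trivial connection on $Y$ is a nondegenerate critical point. So as the perturbation tends to zero, irreducible critical points subconverge to nontrivial flat connections. Since $c$ normally generates $\pi_1(Y)$, these flat connections have $u\ne0$, and hence $u\ge3\sigma$.

For small perturbations, therefore, $u(a_t)>2\sigma$ when $t\ll0$. We may also assume that the perturbation term in the flow equation $\dot a_t=\pm(*F_{a_t}+V(a_t))$ satisfies $\|V\|_{L^2}\le\delta/2$. There are two cases.

*Suppose $u(a_0)\ge\sigma$.* For a disk $\Delta$, radial gauge gives $|\operatorname{hol}_A(\partial\Delta)|\le\int_\Delta|F_A|$. Apply this to the disks $D^2\times\{z\}\subset H_i$ and integrate over $z$. This gives
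$$\sigma\le u(a_0)\le C_2\|F_A\|_{L^2(\bigcup H_i)}.$$
Hence $\mathcal E\ge(\sigma/C_2)^2$.

*Suppose $u(a_0)<\sigma$.* Then there is an interval $I$ on which $u(a_t)$ stays in $[\sigma,2\sigma]$ and changes by $\sigma$. By (3),
$$\int_I\|\dot a_t\|_{L^2(B)}\,dt\ge\sigma/C_1.$$
By Step 2 and the flow equation, $\|\dot a_t\|_{L^2(B)}\ge\delta/2$ on $I$. Hence $\mathcal E\ge\sigma\delta/(2C_1)$.

In (4), let the perturbations tend to zero. Then let $r\downarrow r_0(Y)$ and $r'\uparrow r_0(Y')$. The theorem follows with
$$\varepsilon=C_0^{-1}\min\{(\sigma/C_2)^2,\ \sigma\delta/(2C_1)\}.\qquad∎$$

We apply this twice. Both times $B$ is the exterior of a knot with Alexander polynomial one, so the commutator subgroup of $\pi_1(B)$ is perfect.

**Proposition 5.2.** *Let $P$ be Whitehead-like.*

1. *There is $\varepsilon>0$ such that, for every knot $J$, every $n\ge2$ and either sign,*
$$\rho(\pm P^{n+1}(J))\ge\rho(\pm P^n(J))+\varepsilon.$$
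2. *If $\rho(P(K))<\infty$, there is a knot $K'\succeq K$ with $\rho(P(K'))<\rho(P(K))$.*

*Proof.* (1) There is a mirror pattern $\bar P$, also Whitehead-like, with $-P(J)=\bar P(-J)$. So it suffices to treat the plus sign. Replacing $J$ by $P^{n-2}(J)$, we may assume $n=2$.

Let $k=k(P)$. Let $B$ be the result of $1/k$ surgery on the pattern $P^2$ in its solid torus, so that
$$S^3_{1/k}(P^2(J))=B\cup E_J.$$

Since $P(U)$ is unknotted, $1/k$ surgery on it turns the axis into a knot $A_1\subset S^3$. Then $B$ is the exterior of the satellite of $A_1$ with pattern $\eta\subset S^3\setminus P(U)$. This pattern is Whitehead-like, so $B$ is the exterior of a knot with Alexander polynomial one.

Let $c\subset B$ be the longitude of $P^2$. Killing $c$ also kills the meridian of $P^2$. The quotient of $\pi_1(B)$ is therefore the group $\mathbb Z$ of the solid torus, because the winding number is zero. So $c$ normally generates the commutator subgroup of $\pi_1(B)$.

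As in Lemma 3.5, $c$ normally generates $\pi_1(B\cup E_J)$, and $+1$ surgery on $c$ gives $S^3_{1/(k+1)}(P^2(J))$. The pair $(B,c)$ does not depend on $J$. Theorem 5.1 and (2) give
$$\rho(P^3(J))\ge f_k(P^2(J))\ge f_{k+1}(P^2(J))+\varepsilon\ge\rho(P^2(J))+\varepsilon.$$

(2) At each crossing of a diagram of $K$, take the small circle around the two strands that has linking number zero with $K$. These circles form an unlink $c\subset E_K$. Killing them identifies all the Wirtinger generators, so $c$ normally generates the commutator subgroup of $\pi_1(E_K)$.

Let $K'\subset S^3$ be the image of $K$ after $+1$ surgery on $c$. Undoing these twists shows that $K'\succeq K$.

Take $B=E_{P(K)}\supset E_K$. The quotient of $\pi_1(B)$ by $c$ is $\pi_1(E_{P(U)})=\mathbb Z$. So $c$ normally generates the commutator subgroup of $\pi_1(B)$. It follows that $c$ normally generates $\pi_1(S^3_{1/m}(P(K)))$ for every $m$. The framings and linking numbers of $c$ can be computed inside $E_K$, so they are the same as in $S^3$.

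Theorem 5.1 gives $\varepsilon'>0$ with $f_m(P(K'))+\varepsilon'\le f_m(P(K))$ for all $m$. Take the infimum over $m$. ∎

In particular, $\rho(D_n)$ is finite for every $n$, but grows at least linearly in $n$.

**Proof of Theorem B.** Let $b$ be the infimum of $\rho(\pm P^n(K))$ over all knots $K$ and both signs. It is finite by the hypothesis and Proposition 4.1(3). By Propositions 5.2(1) and 4.1(1),
$$\rho\ge b+\varepsilon\quad\text{on}\quad H=\langle P^{n+1}(\mathcal C)\rangle.$$

Choose $K$ and a sign with $\rho(\pm P^n(K))<b+\varepsilon$. Replacing $P$ by $\bar P$ does not change the subgroups in question, so we may assume the sign is plus.

Make every crossing in a diagram of $K$ positive, and call the resulting knot $K_1$. Then $K_1\succeq K$ and $K_1\succeq U$. Apply Proposition 5.2(2) repeatedly to the Whitehead-like pattern $P^n$. This gives knots $K_i\succeq U$ with
$$b+\varepsilon>\rho(P^n(K_1))>\rho(P^n(K_2))>\cdots.$$
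Also $P^n(K_i)\succeq U$, so $\rho(-P^n(K_i))=\infty$. By Lemma 4.2, the knots $P^n(K_i)$ are independent modulo $H$. ∎

**Remark 5.3.** For $P=Wh$, the two remaining levels follow from known results. For $n=0$, use Tristram–Levine signatures.

For $n=1$, use the branched double cover $\Sigma_2(Wh(J))=S^3_{1/2}(J\#J^r)$ and the homology cobordism homomorphisms $\phi_j$ of [DHST]. These vanish on $Y$ when the torsion order of $HF_{\rm red}(Y)$ is less than $j$. If $J$ is itself a Whitehead double, then $J\#J^r$ has genus at most two, so that order is at most three [G]. Thus $\phi_j\circ\Sigma_2$ vanishes on $\langle Wh^2(\mathcal C)\rangle$ for $j\ge4$. On the other hand, the involutive surgery formula for even denominators [HHSZ, DHMS] gives $\phi_j(\Sigma_2(Wh(T_{2,2i+1})))=\pm\delta_{ij}$.

## 6. Proof of Theorem C

We first show that any variation of $\tau^\sharp$ under a satellite operator is already visible on sums of the knots $D_n$.

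Let $X$ be a 2-handlebody equipped with an $SO(3)$ bundle. Call it *essential* if the framed instanton map $I^\sharp(S^3)\to I^\sharp(\partial X)$ induced by the punctured $X$ is nonzero over $\mathbb Q$. Let $X_n(K)$ denote the trace of $n$-surgery on $K$. We use the following standard facts [S, BS1; see also BS2, §3].

* A sub-handlebody of an essential handlebody is essential, by the composition law.
* A boundary connected sum of essential handlebodies is essential, by the Künneth formula.
* $X_{-1}(U)$ with the trivial bundle is essential, by the blow-up formula.
* For $n\ge1$, the trace $X_n(K)$ with its standard bundle is essential if and only if $n<\nu^\sharp(K)$. The value of $w_2$ of this bundle on the generator of $H_2$ depends only on $n$.

The next lemma adapts the proof of quasi-additivity of $\nu^\sharp$ in [BS1].

**Lemma 6.1.** *Suppose $X=X_k(C)$, with $k\ne0$, is essential for some bundle. Let $K\subset S^3\setminus C$ have linking number zero with $C$. If $K$ is isotopic in $\partial X$ to a knot $K'$ contained in a ball, then $\tau^\sharp(K)\ge\tau^\sharp(K')$.*

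*Proof.* Let $L$ be any knot with $\nu^\sharp(K'\#L)\ge2$, and put $n=\nu^\sharp(K'\#L)-1$. Tie $L$ locally into $K$, and attach an $n$-framed handle to $X$ along $K\#L$.

Seifert framings are intrinsic in the rational homology sphere $\partial X$. So the resulting manifold is $X\natural X_n(K'\#L)$, which is essential. It contains $X_n(K\#L)$ as a sub-handlebody.

The generators of $H_2(X_n(K\#L))$ and $H_2(X_n(K'\#L))$ agree up to sign, since each generates the orthogonal complement of $H_2(X)$. So the bundle restricts to the standard one on $X_n(K\#L)$. Hence
$$\nu^\sharp(K\#L)\ge\nu^\sharp(K'\#L).$$

Choose $L_0$ with $\tau^\sharp(K'\#L_0)>0$. For large $N$, we may apply this inequality to one summand at a time, obtaining
$$\nu^\sharp(\#^N(K\#L_0))\ge\nu^\sharp(\#^N(K'\#L_0)).$$
Divide by $2N$ and let $N\to\infty$. ∎

**Lemma 6.2.** *For every pattern $S$ and knot $K$ there is $N\geq 1$ such that $\tau^\sharp(S(J))\ge\tau^\sharp(S(K))$ for all strongly quasipositive knots $J$ of genus at least $N$.*

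*Proof.* Suppose first that $S$ has winding number zero. Let $S_k$ be the satellite with pattern $S$ of the unknot with framing $-k$.

As in Proposition 3.3, for some $k\ge1$ the $0$-framed knot $K$ is obtained from the $(-k)$-framed unknot by right-handed twists. The twisting circles have linking number zero with the satellites. Applying Lemma 6.1 to each twist, with $X=X_{-1}(U)$, gives
$$\tau^\sharp(S_k)\ge\tau^\sharp(S(K)).$$

If $J$ has genus at least $k+1$, then $\nu^\sharp(J)>k$ by (T1). So $X_k(J)$ is essential. Place $S(J)$ in a neighborhood of the $k$-framed push-off of $J$. In $\partial X_k(J)$ this push-off bounds a disk, and its original $0$-framing becomes the framing $-k$. Thus $S(J)$ is isotopic there to a local copy of $S_k$. Lemma 6.1 gives $\tau^\sharp(S(J))\ge\tau^\sharp(S_k)$, as required.

Now suppose the winding number $w$ is nonzero. Reversing $S$ if necessary, assume $w>0$. The pattern $S$ and the $(w,1)$ cable cobound a surface in $S^1\times D^2\times I$. Hence $\tau^\sharp(S(J))\ge\tau^\sharp(J_{w,1})-C$, with $C$ independent of $J$.

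Write $J$ as the closure of a $b$-strand braid of writhe $e$, with $e-b=2g(J)-1$. Then $J_{w,1}$ is the closure of a $wb$-strand braid of writhe
$$w^2e+(w-1)(1-we)=we+w-1.$$
By (T1), $\tau^\sharp(J_{w,1})\ge w\,g(J)$. So $\tau^\sharp(S(J))\ge w\,g(J)-C$, which proves the claim. ∎

We also need a variant of $\rho$ that behaves well under all satellite operations:
$$v(K)=\sup\{r_0(Z):(Z,U)\succeq(S^3,K)\},\qquad\sup\emptyset=0.$$
This is a concordance invariant.

**Lemma 6.3.**

1. *$v(K\#K')\ge\min\{v(K),v(K')\}$, and $v(-K)=\infty$ if $K\succeq U$.*
2. *$v\le\rho$.*
3. *$v(S(K)\#-S(K'))\ge v(K\#-K')$ for every pattern $S$.*
4. *$v(D_n)\to\infty$.*

*Proof.* Part 1 follows from (R2) and $r_0(S^3)=\infty$. Part 2 follows from Lemma 3.1 and (R1).

For part 3, suppose $(Z,U)\succeq(S^3,K\#-K')$. Summing with $K'$ gives $(Z,K')\succeq(S^3,K)$, where $K'$ lies in a ball in $Z$. Apply $S$ using Lemma 3.1, and then sum with $-S(K')$. This gives $(Z,U)\succeq(S^3,S(K)\#-S(K'))$.

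For part 4, Proposition 3.3 with $k=k(Wh)$ gives $v(D_n)\ge f_k(D_{n-1})\ge\rho(D_{n-1})$. This tends to infinity by Proposition 5.2(1). ∎

**Proof of Theorem C.** After mirroring everything if necessary, there is a knot $K$ with $\tau^\sharp(R(P(K)))>\tau^\sharp(R(P(U)))$. Take $N$ from Lemma 6.2 for this $K$ and $S=R\circ P$. Put
$$J_n=\#^ND_n,\qquad x_n=P(J_n)\#-P(U)\qquad(n\ge1).$$
Each $J_n$ is strongly quasipositive of genus $N$, has Alexander polynomial one, and satisfies $J_n\succeq U$. Lemma 6.3 gives
$$v(-x_n)\ge v(-J_n)=\infty,\qquad v(x_n)\ge v(J_n)\ge v(D_n)\longrightarrow\infty.$$

By the choice of $N$, the knot $y_n=R(P(J_n))\#-R(P(U))$ has $\tau^\sharp(y_n)>0$. Therefore
$$v(x_n)\le v(y_n)\le\rho(y_n)<\infty.$$
So $v(x_n)$ takes infinitely many finite values. By Lemma 4.2, infinitely many of the $x_n$ are linearly independent. Since $x_n$ and $P(J_n)$ differ by a fixed class, the knots $P(J_n)$ generate a subgroup of infinite rank. ∎
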